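# Wave operators and dispersive estimates for magnetic Schrödinger operators in dimensions $n\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=(-i\nabla-A)^2+V$ on $\mathbb R^n$, $n\ge3$, where $A$ and $V$ are sufficiently smooth and decaying but of arbitrary size. For a nonzero magnetic field, we determine all $p\in[1,\infty]$ for which the wave operators are bounded on $L^p$, with no spectral assumption. If zero energy is regular, the answer is $1<p<\infty$. We also give a necessary and sufficient condition for the $L^1\to L^\infty$ dispersive estimate with decay $|t|^{-n/2}$.

## 1. Introduction

Let $n\ge 3$, $D=-i\nabla$, $H_0=-\Delta$ and $H=(D-A)^2+V$. We assume that $A$ and $V$ are real and
$$|\partial^\alpha A(x)|+|\partial^\alpha V(x)|\le C\langle x\rangle^{-N},\qquad |\alpha|\le N. \tag{1}$$
The wave operators $W_\pm=\operatorname{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}$ satisfy $f(H)P_{ac}=W_\pm f(H_0)W_\pm^*$. Their $L^p$ bounds therefore transfer estimates from $H_0$ to $H$.

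### Previous results

For $A=0$, Yajima [Y1] initiated the $L^p$ theory. The ranges of $p$ in the presence of zero-energy states were studied in [GG, Y2], and the endpoints recently in [CMY]. For $(-\Delta)^m+V$, see [EGL, CSWY]. All these works treat perturbations of order zero.

Much less is known for $A\ne0$.

* Erdoğan, Goldberg and Schlag [EGS] proved Strichartz estimates for large $A$. They noted that $L^1\to L^\infty$ bounds were unknown for any $A\neq0$.
* Beceanu and Kwon [BK] proved the $L^1\to L^\infty$ bound for $n=3$. They assume that zero is regular both for $H$ and for $H_0-(H-H_0)$.
* For scale-invariant potentials, where variables separate, see [FFFP] for time decay and [FSWZZ] for intertwining operators. D'Ancona, Gao and Zhang [DGZ] proved $L^p$ bounds for the wave operators of such potentials in the plane.

To my knowledge, no $L^p$ bound for $W_\pm$ with $p\ne2$ was known for general short-range magnetic potentials in any dimension $n\geq3$, even for small $A\in C_c^\infty$. The same applies to the $L^1\to L^\infty$ bound for $n\ge4$.

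### New results

Let $\mathcal N$ be the space of solutions of $Hu=0$ that tend to $0$ at infinity. Define
$$\sigma=\begin{cases}0&\text{if every }u\in\mathcal N\text{ is }O(|x|^{-n}),\\ 2&\text{if }n\ge4\text{ and some }u\in\mathcal N\text{ is not }O(|x|^{1-n}),\\ 1&\text{otherwise.}\end{cases}$$
Thus $\sigma\le n-2$, and $\sigma=0$ in the regular case $\mathcal N=\{0\}$. We put $n/0=\infty$. "Bounded on $L^p$" means that the $L^p$ inequality holds on $L^2\cap L^p$.

There is $N=N(n)$ such that (1) implies the following two theorems.

**Theorem 1.**

(a) For $1<p<\infty$, $W_\pm$ is bounded on $L^p$ if and only if $p<n/\sigma$ or $p=2$.

(b) If $dA\not\equiv0$, then $W_\pm$ is unbounded on $L^1$ and on $L^\infty$.

**Theorem 2.**

(a) The estimate $\|e^{-itH}P_{ac}\|_{L^1\to L^\infty}\lesssim|t|^{-n/2}$ holds for all $t\ne0$ if and only if $\sigma=0$.

(b) Let $\zeta\in C^\infty(\mathbb R)$ vanish on $(-\infty,4]$ and equal $1$ near $+\infty$. For any value of $\sigma$ and any $\varepsilon>0$,
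$$\|e^{it\sqrt H}H^{-\frac{n+1}4-\varepsilon}\zeta(H)\|_{L^1\to L^\infty}\lesssim|t|^{-\frac{n-1}2}.$$

Cardoso, Cuevas and Vodev [CCV, (1.25)] posed estimate (b) as an open problem, even for small smooth $A$; see [BK] for related wave estimates when $n=3$. For $n=3$, part (a) removes the second spectral condition of [BK], but it requires more smoothness and decay than [BK]. We do not optimize $N$.

### Method

We use the key idea of Erdoğan, Green and LaMaster [EGL]. They avoid long expansions of the inverse Birman–Schwinger operator. Instead they show that, after multiplication by a power of the frequency, it obeys symbol estimates, which are stable under products and inversion. They then prove one $L^p$ bound for all such symbols.

In [EGL] this is done near zero energy. We use it also near infinite energy, where the Born terms of a first-order perturbation do not decay. Two further ingredients are needed:

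* At high energy the symbol estimates come from the similarity group of $\mathbb R^n$, in the spirit of Klainerman's vector field method. The resulting symbol has order one.
* The first Born term can absorb one derivative. After lifting to a paraboloid, its derivative is a Calderón–Zygmund operator.

## 2. Preliminaries

We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, $e_\xi(x)=e^{ix\cdot\xi}$, $\lambda=|\xi|$ and $\langle f,g\rangle=\int f\bar g$. Let $H^{k,s}=\langle x\rangle^{-s}H^k$ and $L^{2,s}=H^{0,s}$.

A *Mikhlin symbol* satisfies $|\partial^\beta m|\lesssim\lambda^{-|\beta|}$ for $|\beta|\le n+2$. Then $m(D)$ is bounded on $L^p$ for $1<p<\infty$. The class
$$\mathcal D=\{f:\hat f\in C_c^{n+2}(\mathbb R^n\setminus0)\}$$
is dense in $H^1$ and in $L^2\cap L^p$ for $1<p<\infty$. Fix a real radial $\chi\in C_c^\infty(\{|\xi|<2\})$ equal to $1$ for $|\xi|\le1$.

We use the following known facts.

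**Resolvent bounds.** The operator $H$ has no positive eigenvalues [KT]. It has no singular continuous spectrum, and $W_\pm$ exist and are complete. The limit $R(\lambda)=(H-\lambda^2-i0)^{-1}:L^{2,1}\to H^{2,-1}$ exists in norm, locally uniformly in $\lambda>0$ [Ag]. Combining this with [EGS, Proposition 4.3] or [CCV, Corollary 1.3], for every $\lambda_0>0$ we have
$$\|\partial^\alpha R(\lambda)\|_{L^{2,1}\to L^{2,-1}}\lesssim\lambda^{|\alpha|-1},\qquad|\alpha|\le1,\quad \lambda\ge\lambda_0. \tag{2}$$
The same holds for the free resolvent $R_0(\lambda)$. Its convolution kernel is
$$r_\lambda(x)=|x|^{2-n}h(\lambda|x|),\qquad h(z)=c_nz^{n/2-1}H^{(1)}_{n/2-1}(z). \tag{3}$$

**Smoothing** [KY]. For $n\ge 3$,
$$\int_{\mathbb R}\|\langle x\rangle^{-1}e^{itH_0}f\|_{H^{1/2}}^2\,dt\lesssim\|f\|_2^2. \tag{4}$$

**Singular integrals** [CW]. On a doubling metric measure space, let $T$ be bounded on $L^2$ and have kernel $K$ off the diagonal. Suppose that $K$ and its transpose satisfy Hörmander's condition
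$$\sup_{x,x'}\int_{\rho(x,y)\ge2\rho(x,x')}|K(x,y)-K(x',y)|\,dy<\infty,$$
where $\rho$ is the metric. Then $T$ is bounded on $L^p$ for $1<p<\infty$.

Complex conjugation exchanges $W_+(A,V)$ and $W_-(-A,V)$ and preserves $\sigma$. So it suffices to treat $W=W_-$. Put
$$Q=H-H_0=-2A\cdot D+i\operatorname{div}A+|A|^2+V,\qquad M(\lambda)=I+QR_0(\lambda).$$
Then $M(\lambda)^{-1}=I-QR(\lambda)$. Taking the Abel limit in the definition of $W$ gives the usual stationary formula for $f\in\mathcal D$:
$$Wf=(2\pi)^{-n}\int\psi_\xi\hat f(\xi)\,d\xi,\qquad \psi_\xi=e_\xi-R_0(\lambda)F_\xi,\qquad F_\xi=Q\psi_\xi=M(\lambda)^{-1}Qe_\xi. \tag{5}$$
Define
$$a(x,\xi)=e^{-ix\cdot\xi}\psi_\xi(x),\qquad b(x,\xi)=e^{-ix\cdot\xi}F_\xi(x).$$

## 3. The first Born term

### 3.1 A metric from the paraboloid

Let $\iota x=(x,|x|^2)\in\mathbb R^{n+1}$ and $\|(z,\tau)\|=\max(|z|,|\tau|)$. Define the metric
$$\rho(x,y)=\|\iota x-\iota y\|$$
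on $\mathbb R^n$, and let $B(x,r)$ denote its balls.

**Lemma 3.** Let $\Lambda=\langle x\rangle+\sqrt r$. Then
$$|B(x,r)|\approx \frac r\Lambda\min(r,\Lambda)^{n-1}. \tag{6}$$
For every Euclidean ball $\mathcal E$ of radius $L$,
$$\frac{|B(x,r)\cap\mathcal E|}{|B(x,r)|}\lesssim\frac L{\min(r,\langle x\rangle)}. \tag{7}$$

*Proof.* If $|x|\le2$ and $r\le1$, then $B(x,r)$ lies between Euclidean balls of radii $r/5$ and $r$. If $r\ge\max(1,|x|^2/4)$, then
$$\{|y-x|<\sqrt r/5\}\subset B(x,r)\subset\{|y|<\sqrt{5r}\}.$$
Both claims follow in these two cases.

In the remaining case, $|x|\ge2$ and $r\le|x|^2/4$. The ball then lies in $\{|x|/2\le|y|\le2|x|\}$, where
$$\rho(x,y)\approx|x|\left(\big||x|-|y|\big|+\left|\frac x{|x|}-\frac y{|y|}\right|\right).$$
In polar coordinates it is comparable to the product of an interval of length $r/|x|$ and a cap of radius $\min(1,r/|x|)$. This gives (6). The directions of points of $\mathcal E\cap B(x,r)$ lie in a cap of radius $O(L/|x|)$, which gives (7). ∎

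By (6), $(\mathbb R^n,\rho,dx)$ is doubling, and
$$|B(x,r)|\lesssim\frac{r^n}{\langle x\rangle+r},\qquad \sup_x\int\rho(x,y)^{1-n}\,dy<\infty. \tag{8}$$
For the second bound, sum $r^{1-n}|B(x,r)|\lesssim\min\big(r/\langle x\rangle,(\Lambda/r)^{n-2}\big)$ over dyadic $r$.

### 3.2 The kernel and its mapping properties

For a Schwartz function $w$ and $f\in\mathcal D$, set
$$\Omega_wf=(2\pi)^{-n}\int R_0(\lambda)[we_\xi]\,\hat f(\xi)\,d\xi=\lim_{\varepsilon\downarrow0}i\int_0^\infty e^{-\varepsilon t}e^{-itH_0}we^{itH_0}f\,dt. \tag{9}$$
The next computation is a form of Yajima's formula for the first Born term [Y1]. We have
$$(e^{-itH_0}e_\eta e^{itH_0}f)(x)=e^{ix\cdot\eta-it|\eta|^2}f(x-2t\eta).$$
Insert the Fourier representation of $w$ in (9). The resulting integral converges absolutely at $\varepsilon=0$, because $\int_0^\infty|f(x-2t\eta)|\,dt\lesssim|\eta|^{-1}$. Substituting $y=x-2t\eta$ and $v=1/(2t)$ shows that $\Omega_w$ has kernel
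$$\Phi(\iota x-\iota y),\qquad \Phi(z,\tau)=\frac i{2(2\pi)^n}\int_0^\infty\hat w(vz)e^{iv\tau/2}v^{n-2}\,dv\quad(z\ne0).$$

Let $\|w\|_*=\|w\|_{H^{k_0,k_0}}$, with $k_0=k_0(n)$ large. Then
$$|\nabla^j\Phi(z,\tau)|\lesssim\|w\|_*\,\|(z,\tau)\|^{1-n-j},\qquad j=0,1,2. \tag{10}$$
Indeed, put $m=n-1+j$ and $\kappa=\tau/(2|z|)$. A derivative of $\Phi$ of order $j$ is a constant times
$$|z|^{-m}\int_0^\infty(\partial^\alpha\hat w)(vz/|z|)\,v^{m-1}e^{iv\kappa}\,dv,\qquad|\alpha|\le j.$$
This integral is $O(\|w\|_*\langle\kappa\rangle^{-m})$, by $m$ integrations by parts in which the first $m-1$ boundary terms vanish. This proves (10). Since $\{z=0\}$ has codimension $n\ge3$, it does not obstruct the use of (10) in the mean value inequality.

**Proposition 4.** Each of the following operators has $L^p$ norm $\lesssim\|w\|_*$:

(a) $\Omega_w$, for $1\le p\le\infty$;

(b) $\Omega_w\partial_j$, for $1<p<\infty$;

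(c) $\Omega_w|D|^{-s}$, for $0<s\le n-2$ and $1<p<n/s$.

*Proof.* Normalize $\|w\|_*=1$. Part (a) follows from (8), (10) and Schur's test.

(b) The operator $\langle x\rangle w\partial_j\langle x\rangle$ maps $H^{1/2}$ to $H^{-1/2}$. So (9), (4) and Cauchy–Schwarz give the $L^2$ bound. Off the diagonal, the kernel of $\Omega_w\partial_j$ is
$$K(x,y)=(\partial_{z_j}\Phi)(\iota x-\iota y)+2y_j(\partial_\tau\Phi)(\iota x-\iota y).$$
Write $\rho=\rho(x,y)$. By (10) and $\langle y\rangle\le\langle x\rangle+\rho$,
$$|K(x,y)-K(x',y)|\lesssim r(\langle x\rangle+\rho)\rho^{-n-1}\quad\text{if }r=\rho(x,x')\le\rho/2,$$
$$|K(x,y)-K(x,y')|\lesssim r(\langle y\rangle+\rho)\rho^{-n-1}\quad\text{if }r=\rho(y,y')\le\rho/2.$$
Integrate the first bound in $y$ and the second in $x$. By (8), the shell $\rho\approx2^lr$ contributes $O(2^{-l})$ in each case. Both Hörmander conditions therefore hold, which proves (b).

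(c) First let $s=n-2$. By (3), $|\xi|^{2-n}r_{|\xi|}(x)=|x|^{2-n}r_{|x|}(\xi)$. Since $\hat r_\lambda(y)=(|y|^2-\lambda^2-i0)^{-1}$, this gives
$$Sf(x):=\int|\xi|^{2-n}r_{|\xi|}(x)\hat f(\xi)\,d\xi=|x|^{2-n}\int\frac{f(y)\,dy}{|y|^2-|x|^2-i0}.$$
Put $u=|x|^2$ and $g(v)=\frac12v^{n/2-1}\int_{S^{n-1}}f(\sqrt v\,\omega)\,d\omega$. With $\theta=(n/2-1)(1-p)$, we have
$$\|Sf\|_p^p=c\int_0^\infty\left|\int_0^\infty\frac{g(v)\,dv}{v-u-i0}\right|^pu^\theta\,du,\qquad\int_0^\infty|g|^pv^\theta\,dv\lesssim\|f\|_p^p.$$
The Hilbert transform is bounded on $L^p(|u|^\theta du)$ for $-1<\theta<p-1$. Hence $S$ is bounded on $L^p$ for $1<p<n/(n-2)$. By (9),
$$\Omega_w|D|^{2-n}f(x)=(2\pi)^{-n}\int w(z)\,\big(S[f(\cdot+z)]\big)(x-z)\,dz.$$
Minkowski's inequality finishes the case $s=n-2$.

For $0<s<n-2$, let $\chi_\varepsilon(\xi)=\chi(\varepsilon\xi)-\chi(\xi/\varepsilon)$ and consider the analytic family $\Omega_w|D|^{-z}\chi_\varepsilon(D)$. By Mikhlin's theorem and the cases already proved, it is bounded on $L^{p_0}$ for $1<p_0<\infty$ when $\operatorname{Re}z=0$, and on $L^{p_1}$ for $1<p_1<n/(n-2)$ when $\operatorname{Re}z=n-2$. The bounds are polynomial in $\operatorname{Im}z$ and uniform in $\varepsilon$. Stein's interpolation theorem gives the range $s/n<1/p<1$ at $z=s$. Finally, $\chi_\varepsilon(D)f=f$ for $f\in\mathcal D$ and small $\varepsilon$. ∎

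## 4. The symbol estimate

**Proposition 5.** Given $k$, if $N$ is large enough in terms of $n$ and $k$, then
$$\|\partial_\xi^\beta b(\cdot,\xi)\|_{H^{k,k}}\lesssim(\lambda+\lambda^{-\sigma})\lambda^{-|\beta|},\qquad|\beta|\le k,\quad \xi\ne0.$$

In the proof, $l$ and $s$ are large integers depending only on $n$ and $k$. The integer $N$ is chosen last.

### 4.1 Frequencies $\lambda\ge\lambda_0$, for any fixed $\lambda_0>0$

Consider a similarity $gx=\mu Ox+x_0$, with $\mu>0$ and $O\in SO(n)$. Put
$$U_gf=f\circ g,\qquad \xi_g=\mu^{-1}O\xi,\qquad Q_g=U_gQU_g^{-1}.$$
Then $U_gR_0(\lambda/\mu)=\mu^2R_0(\lambda)U_g$ and $U_ge_{\xi_g}=e^{ix_0\cdot\xi_g}e_\xi$. Applying $U_g$ to (5) at the frequency $\xi_g$ gives
$$\big(I+\mu^2Q_gR_0(\lambda)\big)\big[e_\xi\,b(g\,\cdot,\xi_g)\big]=Q_ge_\xi, \tag{11}$$
$$e_\xi\,\big(a(g\,\cdot,\xi_g)-1\big)=-\mu^2R_0(\lambda)\big[e_\xi\,b(g\,\cdot,\xi_g)\big]. \tag{12}$$
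The resolvent and the plane wave in these identities do not depend on $g$.

The operator $Q_g$ has order one. By (1), its coefficients are $C^l$ functions of $g$ with values in $\langle x\rangle^{-s-n}L^\infty$. So by (2), the maps
$$g\mapsto\mu^2Q_gR_0(\lambda)\in\mathcal B(L^{2,s}),\qquad g\mapsto\lambda^{-1}Q_ge_\xi\in L^{2,s}$$
are bounded in $C^l$ near the identity, uniformly for $\lambda\ge\lambda_0$.

At the identity, the operator in (11) has inverse $I-QR(\lambda)$, which is uniformly bounded by (2). Its inverse is therefore uniformly bounded in $C^l$ on a fixed neighborhood of the identity. Thus $g\mapsto\lambda^{-1}b(g\,\cdot,\xi_g)\in L^{2,s}$ is uniformly bounded in $C^l$ there.

The action $(x,\xi)\mapsto(gx,\xi_g)$ is generated by the vector fields
$$\partial_{x_j},\qquad x\cdot\partial_x-\xi\cdot\partial_\xi,\qquad L^x_{ij}+L^\xi_{ij},$$
where $L^x_{ij}=x_i\partial_{x_j}-x_j\partial_{x_i}$. Let $Z^I$ be any product of at most $l$ of them. Differentiating at the identity, and using (12) and (2), we get
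$$\|Z^Ib(\cdot,\xi)\|_{L^{2,s}}\lesssim\lambda,\qquad\|Z^I(a-1)(\cdot,\xi)\|_{L^{2,-1}}\lesssim1. \tag{13}$$
These derivatives are at first distributional in $(x,\xi)$. Increasing $l$ and using Sobolev embedding makes them classical.

Each of $\xi\cdot\partial_\xi$ and $L_{ij}^\xi$ is a combination of the generators with coefficients affine in $x$. Moreover,
$$\lambda^2\partial_{\xi_j}=\xi_j\,\xi\cdot\partial_\xi+\sum_i\xi_iL^\xi_{ij}.$$
Hence
$$\lambda^{|\beta|}|\partial_x^\alpha\partial_\xi^\beta b|\lesssim\langle x\rangle^{|\beta|}\sum_{|I|\le|\alpha|+|\beta|}|Z^Ib|.$$
With $l,s\ge2k$, this proves the proposition for $\lambda\ge\lambda_0$. In the same way, locally uniformly in $x$,
$$|\partial_x^\alpha\partial_\xi^\beta a(x,\xi)|\lesssim\lambda^{-|\beta|},\qquad|\alpha|+|\beta|\le3,\quad\lambda\ge1. \tag{14}$$

### 4.2 Small frequencies

Following [EGL], write $T=\mathcal O(\omega(\lambda))$ for a Banach-space-valued function $T(\xi)$ if
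$$\|\partial_\xi^\beta T\|\lesssim\omega(\lambda)\lambda^{-|\beta|}\quad\text{for }|\beta|\le k\text{ and small }\lambda.$$
Such bounds multiply. If $T=\mathcal O(1)$ and $T^{-1}$ is uniformly bounded, then $T^{-1}=\mathcal O(1)$. We combine this calculus with a finite-dimensional reduction, as in [JN, EGL]. Let $X=H^{l,s}$ and $Y=H^{l+1,-s}$, so that $Q:Y\to X$ is bounded.

**The free resolvent.** The series and asymptotics of the Hankel function give
$$h(z)=h_0+h_1z+h_2z^2+h_3z^2\log z+\tilde h(z),\qquad|(z\partial_z)^j\tilde h(z)|\lesssim|z|^{5/2}\langle |z|\rangle^{n+j},$$
for $z$ on the positive real and imaginary axes. Here $h_1\ne0$ exactly when $n=3$, and $h_3\ne0$ exactly when $n=4$.

Convolution with a locally integrable kernel of polynomial growth maps $L^{2,s}$ to $L^{2,-s}$ for large $s$. Apply this to the terms of (3), their gradients and their $\lambda\partial_\lambda$ derivatives. With $G_0=(-\Delta)^{-1}$, we obtain in $\mathcal B(X,Y)$
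$$E:=R_0(\lambda)-G_0=\ell(\lambda)P+\lambda^2G_1+\mathcal O(\lambda^{5/2}). \tag{15}$$
Here $\ell(\lambda)=h_1\lambda+h_3\lambda^2\log\lambda$, $Pf$ is the constant function $\hat f(0)$, and $G_1$ is independent of $\lambda$.

**Zero-energy states.** Let $M_0=I+QG_0$. The operator $QG_0$ is compact on $X$, since it maps $X$ to $H^{l+1,s+1}$.

The map $f\mapsto G_0f$ is a bijection from $\ker M_0$ onto $\mathcal N$. To see that it is onto, let $u\in\mathcal N$. Interior elliptic estimates give $f=-Qu\in X$. The function $u-G_0f$ is harmonic and tends to zero, so it vanishes, and $M_0f=0$.

For $f\in X$, Taylor's formula gives
$$G_0f(x)=h_0|x|^{2-n}\int f+(n-2)h_0|x|^{-n}\,x\cdot\!\int yf(y)\,dy+O(|x|^{-n}).$$
So $G_0f=O(|x|^{1-n})$ if and only if $\hat f(0)=0$. It is $O(|x|^{-n})$ if and only if, in addition, $\nabla\hat f(0)=0$.

The form $\langle f,G_0f\rangle$ is positive definite. We may therefore choose a basis $f_1,\dots,f_d$ of $\ker M_0$, possibly empty, such that
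$$u_i=G_0f_i,\qquad\langle f_j,u_i\rangle=\delta_{ij},\qquad\hat f_i(0)=0\ \text{ for }i\ge2.$$
Since $Q$ is symmetric and $Qu_i=-f_i$,
$$\langle Q\phi,u_i\rangle=-\langle\phi,f_i\rangle,\qquad\phi\in Y. \tag{16}$$
Let $X'=\{f\in X:\langle f,u_i\rangle=0\text{ for all }i\}$, and let $\Pi$ be the projection onto $X'$ along $\ker M_0$. By (16), $M_0X\subset X'$. The restriction of $M_0$ to $X'$ is injective, hence invertible by the Fredholm alternative. Since $E\to0$ as $\lambda\to0$,
$$J:=\big[(M_0+\Pi QE)|_{X'}\big]^{-1}\Pi Q=\mathcal O(1)\quad\text{in }\mathcal B(Y,X).$$

**The reduced equation.** By §4.1, $F_\xi\in X$ for every $\xi\ne0$. Write $F_\xi=\sum_jc_jf_j+F'$ with $F'\in X'$. Then
$$c_i(\xi)=\langle F_\xi,u_i\rangle=-\langle\psi_\xi,f_i\rangle. \tag{17}$$
The equation $M(\lambda)F_\xi=Qe_\xi$ reads $M_0F'=Q(e_\xi-EF_\xi)$. Applying $\Pi$, and separately pairing with $u_i$, gives
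$$F_\xi=\sum_jc_j(f_j-JEf_j)+Je_\xi,\qquad\langle EF_\xi,f_i\rangle=\overline{\hat f_i(\xi)}. \tag{18}$$

Call $i$ *resonant* if $n\le4$ and $\hat f_i(0)\ne0$. Only $i=1$ can be resonant. Set $\ell_i=\ell(\lambda)$ if $i$ is resonant, and $\ell_i=\lambda^2$ otherwise. By (15), the functional $\ell_i^{-1}\langle E\,\cdot,f_i\rangle$ is $\mathcal O(1)$ on $X$. Also $e_\xi=\mathcal O(1)$ in $Y$. So (18) yields
$$\Gamma c=\vartheta+\mathcal O(1),\qquad\Gamma_{ij}=\frac{\langle E(f_j-JEf_j),f_i\rangle}{\ell_i}=\mathcal O(1),\qquad\vartheta_i=\frac{\overline{\hat f_i(\xi)}}{\ell_i}. \tag{19}$$

We claim that $\Gamma$ has an invertible limit as $\lambda\to0$. The terms containing $JEf_j$ tend to zero. By (15), a resonant row tends to $(|\hat f_1(0)|^2,0,\dots,0)$, and in the other rows $\Gamma_{ij}\to\langle G_1f_j,f_i\rangle$.

If $i$ and $j$ are nonresonant, then $u_i,u_j\in L^2$. Using (15) along the imaginary axis, we find
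$$\langle G_1f_j,f_i\rangle=\lim_{\kappa\downarrow0}(2\pi)^{-n}\int\frac{\hat f_j\overline{\hat f_i}}{|\eta|^2(|\eta|^2+\kappa^2)}\,d\eta=\langle u_j,u_i\rangle.$$
This Gram matrix is invertible. The limit of $\Gamma$ is thus block triangular with invertible diagonal blocks, as claimed. Hence $\Gamma^{-1}=\mathcal O(1)$.

It remains to estimate $\vartheta$.

* If $\sigma=0$, no index is resonant and every $\hat f_i$ is $\mathcal O(\lambda^2)$.
* If $\sigma=1$, then $\hat f_i=\mathcal O(\lambda)$ for every nonresonant $i$. A resonant index can occur only for $n=3$, where $\ell=h_1\lambda$.
* If $\sigma=2$, we use $1/\ell_i=\mathcal O(\lambda^{-2})$.

In every case $\vartheta=\mathcal O(\lambda^{-\sigma})$. By (19) and (18), $c=\mathcal O(\lambda^{-\sigma})$ and $F_\xi=\mathcal O(\lambda^{-\sigma})$ in $X$. Therefore $b=\mathcal O(\lambda^{-\sigma})$ in $H^{l,s-k}$. This proves Proposition 5. ∎

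**A lower bound.** Equation (19) also gives $|c|\gtrsim|\vartheta|-C$. If $\sigma=1$, then either $n=3$ and the index $1$ is resonant, or some $f_i$ has $\hat f_i(0)=0$ and $\nabla\hat f_i(0)\ne0$. If $\sigma=2$, then $\hat f_1(0)\ne0$. So if $\sigma\ge1$, there is an open cone on which, for small $\lambda$,
$$|c(\xi)|\gtrsim\begin{cases}\lambda^{-2}|\log\lambda|^{-1}&\text{if }(n,\sigma)=(4,2),\\ \lambda^{-\sigma}&\text{otherwise.}\end{cases} \tag{20}$$
Define $c_i(\xi)$ by (17) for all $\xi\neq0$. Then (5) gives
$$\widehat{W^*f_i}=-\overline{c_i}. \tag{21}$$

## 5. Proof of Theorem 1

### 5.1 Boundedness

Apply Proposition 5 with $k=2k_0+2n+2$. This fixes $N(n)$. Expand $b$ in the Hermite functions $w_\gamma$, $\gamma\in\mathbb N_0^n$:
$$b(x,\xi)=\sum_\gamma w_\gamma(x)m_\gamma(\xi).$$
We have $(|x|^2-\Delta)w_\gamma=(n+2|\gamma|)w_\gamma$ and $\|w_\gamma\|_*\lesssim\langle\gamma\rangle^{k_0}$. With $C_\gamma=\langle\gamma\rangle^{-k/2}$, it follows that
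$$|\partial^\beta m_\gamma|\lesssim C_\gamma(\lambda+\lambda^{-\sigma})\lambda^{-|\beta|}\quad(|\beta|\le n+2),\qquad\sum_\gamma C_\gamma\|w_\gamma\|_*<\infty. \tag{22}$$
By (5) and (9), for $f\in\mathcal D$,
$$Wf=f-\sum_\gamma\Omega_{w_\gamma}m_\gamma(D)f. \tag{23}$$
Decompose
$$m_\gamma=|\xi|^{-\sigma}\big[|\xi|^\sigma\chi m_\gamma\big]+\sum_j\xi_j\big[\xi_j|\xi|^{-2}(1-\chi)m_\gamma\big].$$
The brackets are Mikhlin symbols of size $O(C_\gamma)$. Since $\sigma\le n-2$, Proposition 4 and (22) show that $W$ is bounded on $L^p$ for $1<p<n/\sigma$. It is also an isometry on $L^2$.

### 5.2 Sharpness

Since $n/\sigma\ge2$, we need only consider $\sigma\ge1$ and $2<p<\infty$. If $W$ is bounded on $L^p$, then $W^*f_i\in L^{p'}$. By (21) and the Hausdorff–Young inequality, $c\in L^p$. The lower bound (20) then forces $p<n/\sigma$. This proves (a).

### 5.3 The endpoints

Suppose that $W$ is bounded on $L^p$, where $p=1$ or $p=\infty$. We show that $dA=0$.

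By (14) and the Arzelà–Ascoli theorem, along some sequence $\varepsilon\to0$,
$$a(x,\eta/\varepsilon)\to a_0(x,\eta)\quad\text{in }C^2_{loc}\big(\mathbb R^n\times(\mathbb R^n\setminus0)\big).$$
The equation $(H-\lambda^2)\psi_\xi=0$ reads $Ha+2\xi\cdot(D-A)a=0$. Together with (13), this gives
$$\eta\cdot(D-A)a_0=0,\qquad\sup_{\eta\neq0}\|a_0(\cdot,\eta)-1\|_{L^{2,-1}}<\infty. \tag{24}$$

Fix $x_0$ and $f\in\mathcal D$, and let $f_\varepsilon(x)=f((x-x_0)/\varepsilon)$. By (5),
$$(Wf_\varepsilon)(x_0+\varepsilon x)=(2\pi)^{-n}\int a(x_0+\varepsilon x,\eta/\varepsilon)e^{ix\cdot\eta}\hat f(\eta)\,d\eta\ \longrightarrow\ a_0(x_0,D)f(x).$$
Hence $\|a_0(x_0,D)f\|_p\le C\|f\|_p$ on $\mathcal D$, with $C$ independent of $x_0$.

It follows that $a_0(x_0,\cdot)$ agrees on $\mathbb R^n\setminus0$ with the Fourier transform of a measure of total variation $O(C)$. For $p=\infty$, extend the functional $f\mapsto a_0(x_0,D)f(0)$ to $C_0(\mathbb R^n)$ by Hahn–Banach. For $p=1$, take $\hat f=\chi(\delta\,\cdot)-\chi(\cdot/\delta)$ and pass to a weak-$*$ limit of $a_0(x_0,D)f$ as $\delta\to0$.

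In particular, $a_0$ is bounded, and $u(x)=\lim_{\eta\to0}a_0(x,\eta)$ exists for every $x$. Let $\eta\to0$ along each ray in (24). By bounded convergence and Fatou's lemma,
$$\nabla u=iAu\ \text{ in distributions},\qquad u-1\in L^{2,-1}.$$
The equation shows that $u\in C^2$ and that $|u|$ is constant. This constant is nonzero, because $1\notin L^{2,-1}$. Finally,
$$0=\partial_j\partial_ku-\partial_k\partial_ju=i(\partial_jA_k-\partial_kA_j)u,$$
so $dA=0$. ∎

## 6. Proof of Theorem 2

By Theorem 1(b), we cannot use $L^\infty$ bounds for $W$ itself. We estimate its dyadic pieces instead.

Let $\varphi_j(\xi)=\chi(2^{-j}\xi)-\chi(2^{1-j}\xi)$. Let $\tilde\varphi_j=\tilde\varphi(2^{-j}\cdot)$, where $\tilde\varphi\in C_c^\infty(\mathbb R^n\setminus0)$ is real and equals $1$ on $\{1/2\le|\xi|\le2\}$. For $j\ge1$, write
$$W_j=W\tilde\varphi_j(D)=\tilde\varphi_j(D)-T_j.$$

### 6.1 Kernel bounds

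**Lemma 6.** Let $j\ge1$, $x,y_0\in\mathbb R^n$, $L>0$ and $\delta=2^{-j}\langle x\rangle$. Uniformly in these parameters,
$$\int|T_j(x,y)|\,dy\lesssim1,\qquad\int_{|y-x|>L}|T_j(x,y)|\,dy\lesssim\frac\delta L,\qquad\int_{|y-y_0|\le L}|T_j(x,y)|\,dy\lesssim\Big(\frac L\delta\Big)^{1/2}.$$

*Proof.* By (22) and (23), it suffices to treat $\Omega_w\mu(D)$, where $\|w\|_*=1$ and $\mu=C_\gamma^{-1}m_\gamma\tilde\varphi_j$. Put $\kappa_j(z)=2^{jn}\langle2^jz\rangle^{-n-1}$. The convolution kernels of $\mu(D)$ and $|D|^{-2}\mu(D)$ are $O(2^j\kappa_j)$ and $O(2^{-j}\kappa_j)$, respectively.

Fix $x$. Use a smooth cutoff at scale $\delta$ to split $\Phi=\Phi_0+\Phi_1$, with $\Phi_0$ supported in $\|\cdot\|\le2\delta$ and $\Phi_1$ in $\|\cdot\|\ge\delta$. Both pieces satisfy (10). Integration by parts gives
$$\Omega_w\mu(D)f(x)=\int\Phi_0(\iota x-\iota y)\,\mu(D)f(y)\,dy-\int\Delta_y[\Phi_1(\iota x-\iota y)]\,|D|^{-2}\mu(D)f(y)\,dy.$$
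Write $\rho=\rho(x,y)$. Since $\langle y\rangle^2\le\langle x\rangle^2+\rho$,
$$|\Delta_y[\Phi_1(\iota x-\iota y)]|\lesssim\langle y\rangle^2\rho^{-n-1}+\rho^{-n}\lesssim\langle x\rangle(\langle x\rangle+\rho)\rho^{-n-1}.$$
Using (8), we conclude that the kernel of $\Omega_w\mu(D)$ at $(x,\cdot)$ is $O(\nu*\kappa_j)$, where
$$\nu(y)=\min\Big(\frac\rho\delta,\frac\delta\rho\Big)\frac{\langle x\rangle+\rho}{\rho^n}\lesssim\sum_{r\in\delta2^{\mathbb Z}}\min\Big(\frac r\delta,\frac\delta r\Big)\frac{\mathbf 1_{B(x,r)}(y)}{|B(x,r)|}.$$
The first bound follows at once.

Since $B(x,r)\subset\{|y-x|<r\}$, the second integral is at most a constant times
$$\sum_{r>L/2}\frac\delta r+\int_{|z|>L/2}\kappa_j\lesssim\frac\delta L.$$

For the third bound, use (7) and $\delta\le\langle x\rangle$. The ratio in (7) is at most $1$, so it is bounded by its square root. The integral of $\nu$ over any Euclidean ball of radius $L$ is therefore at most a constant times
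$$\sum_r\min\Big(\frac r\delta,\frac\delta r\Big)\Big(\frac L{\min(r,\delta)}\Big)^{1/2}\lesssim\Big(\frac L\delta\Big)^{1/2}.$$
Convolution with $\kappa_j$ preserves this bound. ∎

In particular, $W_j$ is bounded on $L^\infty$ and $W_j^*$ is bounded on $L^1$, uniformly in $j\ge1$.

**Proof of (b).** The operator in question equals
$$\sum_{j\ge1}W_j\Big[e^{it|D|}|D|^{-\frac{n+1}2-2\varepsilon}\zeta(H_0)\varphi_j(D)\Big]W_j^*.$$
By the classical dispersive estimate for the free wave equation, the bracket has $L^1\to L^\infty$ norm $O(2^{-2\varepsilon j}|t|^{-(n-1)/2})$. Summing over $j$ proves (b).

### 6.2 Sufficiency in (a)

Let $m$ be a Mikhlin symbol, $j\in\mathbb Z$ and $L_j=2^j|t|$. The convolution kernel $K_j$ of $(m\varphi_j)(D)e^{-itH_0}$ satisfies
$$|t|^{n/2}|K_j(z)|\lesssim\begin{cases}4^j|t|,&4^j|t|\le1,\\ \mathbf 1_{\{L_j/2\le|z|\le8L_j\}}+(4^j|t|)^{-1},&4^j|t|>1.\end{cases} \tag{25}$$
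The first line follows from $|K_j|\lesssim2^{jn}$. For the second, $|K_j|\lesssim|t|^{-n/2}$ everywhere, because the kernel of $(m\varphi_j)(D)$ is bounded in $L^1$. Outside the indicated annulus, the phase $z\cdot\xi-t|\xi|^2$ has gradient $\gtrsim L_j$ on the support of $\varphi_j$. There, $n+2$ integrations by parts give $|K_j|\lesssim2^{jn}(4^j|t|)^{-n-2}$.

Summing (25) over $j$ gives
$$\|m(D)e^{-itH_0}\|_{L^1\to L^\infty}\lesssim|t|^{-n/2}. \tag{26}$$

Now assume $\sigma=0$. With strong convergence in $L^2$,
$$e^{-itH}P_{ac}=W\chi(D)e^{-itH_0}W^*+\sum_{j\ge1}W_j\varphi_j(D)e^{-itH_0}W_j^*.$$

*Low frequencies.* Insert (23) on both sides of the first term. By (22), the symbols $\chi m_\gamma$ and $\chi m_\gamma\overline{m_{\gamma'}}$ are Mikhlin, with sizes $O(C_\gamma)$ and $O(C_\gamma C_{\gamma'})$. Proposition 4(a) and (26) then bound this term by $C|t|^{-n/2}$.

*High frequencies.* By (25) with $m=1$ and the first bound of Lemma 6, the sum of the absolute values of the remaining kernels at $(x,x')$ is at most
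$$C|t|^{-n/2}\Big(1+\sum_{j\ge1,\ 4^j|t|>1}I_j\Big),\qquad I_j=\iint_{L_j/2\le|y-y'|\le8L_j}|W_j(x,y)|\,|W_j(x',y')|\,dy\,dy'.$$
Cover the domain of $I_j$ by three regions.

1. Suppose $|y-x|\le L_j/8$ and $|y'-x'|\le L_j/8$. This region is empty unless $L_j/4\le|x-x'|\le9L_j$, which holds for at most six values of $j$. Each of them contributes $O(1)$.

2. Suppose $|y-x|>L_j/8$. For fixed $y'$, the variable $y$ also lies in a ball of radius $8L_j$. The kernel of $\tilde\varphi_j(D)$ contributes $O((4^j|t|)^{-1})$ to the $y$ integral. By the last two bounds of Lemma 6, $T_j$ contributes at most a constant times
$$\min\left(\frac{\langle x\rangle}{4^j|t|},\ \Big(\frac{4^j|t|}{\langle x\rangle}\Big)^{1/2}\right).$$
The remaining $y'$ integral is $O(1)$. Both quantities are summable over $\{j:4^j|t|>1\}$, uniformly in $x$ and $t$.

3. The region $|y'-x'|>L_j/8$ is symmetric to the second.

Thus $\sum I_j\lesssim1$, and the dispersive estimate follows.

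### 6.3 Necessity in (a)

Suppose the dispersive estimate holds. Since $f_i\in L^1\cap L^2$, (21) gives
$$\left|\int e^{-it|\xi|^2}|c(\xi)|^2\,d\xi\right|=(2\pi)^n\Big|\sum_i\langle e^{-itH}P_{ac}f_i,f_i\rangle\Big|\lesssim|t|^{-n/2}.$$
Choose a real $\theta\in C_c^\infty(\mathbb R)$ with $\theta\ge\mathbf 1_{[0,1]}$ on $[0,\infty)$. By adjusting $\theta$ on the negative half-line, we can make its moments of order at most $n$ vanish. Then $|\hat\theta(t)||t|^{-n/2}$ is integrable, and Fourier inversion gives
$$\int_{|\xi|\le\varepsilon}|c|^2\,d\xi\le\int\theta(|\xi|^2/\varepsilon^2)\,|c|^2\,d\xi\lesssim\int\varepsilon^2|\hat\theta(\varepsilon^2t)|\,|t|^{-n/2}\,dt\lesssim\varepsilon^n.$$
If $\sigma\ge1$, then (20) makes the left side $\gtrsim\varepsilon^{n-2}$ for small $\varepsilon$, a contradiction. Hence $\sigma=0$. ∎
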